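\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{propo}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{remark}[theo]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\U}{\mathbb{U}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\co}{\mathfrak{o}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\ple}{\preccurlyeq}
\newcommand{\pge}{\succcurlyeq}
\newcommand{\gen}[1]{\langle #1\rangle}
\newcommand{\dgen}[1]{\langle\!\langle #1\rangle\!\rangle}

\begin{document}

\title{Model completeness of transseries with derivation, restricted analytic functions and exponentiation.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\renewcommand{\abstractname}{R\'esum\'e}
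\begin{abstract}
Le corps diff\'erentiel valu\'e des transs\'eries reste mod\`ele-complet lorsqu'on lui adjoint les fonctions analytiques restreintes, avec ou sans l'exponentielle. Ceci d\'emontre une conjecture de Kaplan. Il en r\'esulte que toute trajectoire non oscillante d'un champ de vecteurs analytique admet un d\'eveloppement en transs\'erie.

\begin{center}\textbf{Abstract}\end{center}
The valued differential field of transseries remains model complete when it is expanded by the restricted analytic functions, with or without the exponential. This proves a conjecture of Kaplan. More generally, the theory of $H_T$-fields has a model companion for every power bounded o-minimal theory $T$, and we give its axioms. As a consequence, every subanalytically non-oscillating trajectory of an analytic vector field has a transseries expansion.
\end{abstract}

\tableofcontents

\section{Introduction}
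\subsection{About transseries and non polynomial equations.}
The Newton--Puiseux theorem describes the series which solve an algebraic equation. It also provides a field in which all the solutions can be found. For algebraic differential equations, in the absence of oscillation, the second part has the following counterpart, due to Aschenbrenner, van den Dries and van der Hoeven \cite{ADH}:

\textsl{The ordered valued differential field $\T$ of logarithmic-exponential transseries is model complete, and it is a model of the model companion of the theory of $H$-fields.}

Thus a system of algebraic differential equations and asymptotic inequalities over $\T$ has a solution in $\T$ as soon as it has one in some $H$-field extending $\T$.

The equations of local dynamics are analytic, and seldom polynomial. The Puiseux type theorems for polynomial equations \cite{GS,vdH} have analogues for equations given by power series, due to J.~Cano \cite{Ca}, to F.~Cano, Moussu and Rolin \cite{CMR} in their study of non-oscillating trajectories, and to Matusinski \cite{M} for generalised series of any finite rank. These results describe the support of a series solution given in advance. They do not say whether transseries suffice to solve analytic differential equations.

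Kaplan made this question precise. Let $\T_{\an}$ be the expansion of $\T$ by the restricted analytic functions, and $\T_{\an,\exp}$ its further expansion by the exponential. In \cite{K4} he studies \textsl{$H_T$-fields}, which are $H$-fields carrying a compatible model of an o-minimal theory $T$. He poses the problem of finding a model companion for them. He conjectures that $\T_{\an}$ and $\T_{\an,\exp}$ are model complete, and are models of the corresponding model companions. He obtained model completeness for the expansions of $\T$ by the exponential and by the restricted sine and cosine \cite{K1,K2}; these functions satisfy algebraic differential equations. For power bounded $T$, he constructed spherically complete immediate extensions \cite{K3} and Liouville closures \cite{K4}.

\subsection{Content of the article.}
We prove these conjectures.

\begin{theo}\label{th:A}
The structures $\T_{\an}$ and $\T_{\an,\exp}$, with their derivation and dominance relation, are model complete. They are models of the model companions of the theories of $H_{\an}$-fields and of $H_{\an,\exp}$-fields respectively. The subsets of $\R^n$ definable in them are those definable in $\R_{\an}$ and in $\R_{\an,\exp}$ respectively.
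\end{theo}

This follows from Theorem \ref{th:main}, which gives the model companion for every power bounded $T$, and from Corollary \ref{cor:T}. The method also applies to the trajectories which motivated \cite{CMR} and \cite{M}. A curve $\xi:[0,\infty)\to\R^d$ is \textsl{non-oscillating} for a structure $\mathcal R$ on $\R$ if, for each definable set $S$, either $\xi(t)\in S$ for all large $t$, or $\xi(t)\notin S$ for all large $t$.

\begin{theo}\label{th:B}
Let $\mathcal R$ be $\R_{\an}$ or $\R_{\an,\exp}$. Let $\xi$ be a non-oscillating trajectory of a vector field $X$ on $\R^d$ definable in $\mathcal R$. Then there is $\hat\xi\in\T^d$ with $\hat\xi'=X(\hat\xi)$ such that, for every definable $S\subseteq\R^d$,
\[ \hat\xi\in S(\T)\iff \xi(t)\in S\ \text{ for all large } t. \]
\end{theo}

The main theorem is stated in Section \ref{s:main}. Section \ref{s:transf} gives estimates for multiplicative conjugations and changes of derivation. Section \ref{s:nests} is the core of the paper. As in \cite{M}, we aim at reducing an equation to one which is dominated by its linear part. However, we make no induction on a Weierstrass order or a Newton degree. We regard a minimal equation as a hypersurface in a space of jets, and use two arguments. The first is that certain contact forms are not closed; it shows that $\omega$-freeness is preserved. The second applies the eventual equalizer theorem of \cite{ADH} to the Taylor polynomial of degree two of the equation; it turns the equation into a fixed point equation. Section \ref{s:exist} solves such equations in $\T$ and in suitable extensions of any $H_T$-field. Section \ref{s:proof} concludes with an embedding lemma, whose plan is that of \cite[Chapter 16]{ADH}. We do not address quantifier elimination.

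\section{The main result}\label{s:main}
\subsection{$H_T$-fields.}
An \textsl{$H$-field} is an ordered differential field $K$, with constant field $C$, such that $f>C$ implies $f'>0$, and such that the convex hull $\cO$ of $C$ equals $C+\co$, where $\co$ is the maximal ideal of $\cO$. Let $v:K^\times\to\Gamma$ be the valuation. We write $f\ple g$, $f\prec g$, $f\asymp g$ for $vf\geq vg$, $vf>vg$, $vf=vg$, and $f\sim g$ for $f-g\prec g$. We call $f$ \textsl{infinite} if $f\succ1$, and we put $f^\dagger=f'/f$. The derivation is \textsl{small} if $\partial\co\subseteq\co$.

We fix a complete, model complete, power bounded o-minimal theory $T$ of real closed fields, with language $\cL$ and field of exponents $\Lambda$. An example is $T_{\an}=\mathrm{Th}(\R_{\an})$. Unless otherwise stated, \textsl{definable} means $\cL$-definable with parameters, so the derivation is not used.

\begin{defi}[\cite{FK,K4}]
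A \textsl{$T$-derivation} on a model of $T$ is a map satisfying $H(u)'=\nabla H(u)\cdot u'$ for each $\emptyset$-definable $C^1$ function $H$ on an open set. An \textsl{$H_T$-field} is a model of $T$ with a $T$-derivation making it an $H$-field. Its language is $\cL\cup\{\partial,\ple\}$.
\end{defi}

We write $E\gen A$ for the definable closure of $E\cup A$. Rank and independence refer to this closure. We put $E\dgen y=E\gen{y,y',\ldots}$, and say that $y$ has \textsl{finite order} over $E$ if $E\dgen y$ has finite rank over $E$. This notion is transitive in towers.

By \cite[Section 2]{FK}, the constants form an elementary $\cL$-substructure, and a $T$-derivation extends uniquely to a larger model once its values on a basis are prescribed. Let $H$ be definable over $E$, and let $q$ be independent over $E$. Write $H(Y)=H_0(e,Y)$ with $H_0$ $\emptyset$-definable and $e$ an independent tuple from $E$, and put $H^\partial=\sum_j e_j'\,\partial H_0/\partial e_j$. On an open set containing $q$ and definable over $E$, we have
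\begin{equation}\label{eq:chain}
H(u)'=H^\partial(u)+\nabla H(u)\cdot u',\qquad (\partial_iH)^\partial=\partial_i(H^\partial),
\end{equation}
for every $T$-derivation extending that of $E$.

The ring $\cO$ is $T$-convex in the sense of \cite{DL}. We call $a\in E$ a \textsl{best approximation} of $t$ if $t-a\ple t-b$ for all $b\in E$. The following holds for submodels of a model of $T$ with a $T$-convex valuation ring.
\begin{description}
\item[(V1)] If $t$ has no best approximation in $E$, then $E\gen t$ is an immediate extension of $E$ (the valuation and residue properties, \cite{DS,Ty}).
\item[(V2)] If $E_1$ has rank $r<\infty$ over $E$, then the rank of the residue field extension plus $\dim_\Lambda\Gamma_{E_1}/\Gamma_E$ is at most $r$ (the Wilkie inequality, \cite{D}). In particular, if $t\neq0$ and $vt\notin\Gamma_E$, then $E\gen t$ has the residue field of $E$ and the value group $\Gamma_E\oplus\Lambda vt$.
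\end{description}

In the \textsl{exponential case}, $T$ is the theory of a polynomially bounded expansion $\widetilde\R$ of the real field which defines $\exp|_{[-1,1]}$. By \cite{DMM94} and \cite[Theorem B]{DS}, the theory $T^e$ of $(\widetilde\R,\exp)$ is model complete, and its definable functions are piecewise compositions of $\cL$-definable functions, $\exp$ and $\log$. It is axiomatised over $T$ as follows: $\exp$ is an ordered group isomorphism $K\to K^{>0}$ extending the restricted exponential, $\exp(cf)=(\exp f)^c$ for $c\in\Lambda$, and $\exp f\geq f^n$ for $f\geq n^2$, $n\geq 1$.

An \textsl{exponential $H_T$-field} is an $H_T$-field expanded to a model of $T^e$ with $(\exp f)'=f'\exp f$. For $T=T_{\an}$ these are the $H_{\an,\exp}$-fields \cite[Lemma 2.9]{FK}, and $\T_{\an,\exp}$ is one of them \cite{DMM97,DMM01}. \textsl{Words in square brackets apply to the exponential case only.}

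\subsection{Asymptotic rules.}
We refer to \cite[Chapters 9--11]{ADH} for this subsection. In an $H$-field, nonzero elements $f,g\not\asymp1$ satisfy
\begin{equation}\label{eq:hop}
\begin{gathered}
f\prec g\Leftrightarrow f'\prec g',\qquad f\sim g\Leftrightarrow f'\sim g',\\
f\succ1\Leftrightarrow f^\dagger>0,\qquad 1\prec f\ple g\Rightarrow f^\dagger\ple g^\dagger .
\end{gathered}
\end{equation}
An element $\phi$ is \textsl{active} if $\phi\pge f^\dagger$ for some nonzero $f\not\asymp1$. It then stays active in all extensions, and $g'\prec\phi$ for every $g\ple1$. So $g$ is infinite if and only if $g'$ is active, and the derivation $\delta_\phi=\phi^{-1}\partial$ satisfies $\delta_\phi\cO\subseteq\co$. \textsl{Eventually} means ``for all active $\phi\ple\phi_0$, for some active $\phi_0$''.

The letter $\eta$ ranges over the positive rationals. Let $\phi,\phi_1$ be active and $0<\epsilon\prec1$. Differentiating $\phi_1/\phi$ and $\epsilon^\eta$ gives
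\begin{gather}
\phi_1\ple\phi\ \Rightarrow\ \phi_1^\dagger-\phi^\dagger\prec\phi,\label{eq:act}\\
\phi\ple\epsilon^\dagger\ \Rightarrow\ \epsilon^\eta\phi\prec\phi_1.\label{eq:jam}
\end{gather}
The differential polynomial $\omega(Y)=-2Y'-Y^2$ satisfies
\begin{equation}\label{eq:omega}
\omega(-\phi^\dagger+\phi Z)=\omega(-\phi^\dagger)-\phi^2(2\delta_\phi Z+Z^2).
\end{equation}
Hence the balls $-\phi^\dagger+\phi\co$, for active $\phi$, form a chain, and so do the balls $\omega(-\phi^\dagger)+\phi^2\co$. An $H$-field $K\neq C$ is \textsl{$\omega$-free} if the second chain has empty intersection. Then so has the first, and $K$ has \textsl{asymptotic integration}: every $f\neq0$ is $\sim g'$ for some $g\not\asymp1$. With asymptotic integration, inactive elements stay inactive in extensions.

An $H$-field is \textsl{grounded} if it has a $\ple$-smallest active element. In that case the value of this element is the only one which is not of the form $v(g')$ with $g\not\asymp1$. We call a subfield $E$ \textsl{coinitial} in $K$ if each active element of $K$ dominates an active element of $E$. Clearly $\omega$-freeness passes to coinitial $H$-subfields and to unions of chains. A real closed $H$-field is \textsl{Liouville closed} if each element is both a derivative and a logarithmic derivative.

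For a differential polynomial $P$, let $P^\phi_{\times e}$ be $P(eX)$ written in the variables $X_j=\delta_\phi^jX$. Polynomials are compared through their largest coefficients. An ungrounded $H$-field is \textsl{newtonian} if $P$ has a zero in $\cO$ whenever the dominant part of $P^\phi=P^\phi_{\times1}$ eventually has degree one. We use three theorems of \cite{ADH} about a real closed $H$-field $K$.
\begin{description}
\item[(N1)] If $K$ is $\omega$-free and $P\neq0$, then eventually $P^\phi=g\cdot(N+R)$, where $g\in K^\times$, $R\prec1$, and $N=p(X_0)X_1^k$ with $0\ne p\in C[X_0]$ \cite[13.0.1, 13.3.17]{ADH}.
\item[(N2)] If $K$ is $\omega$-free and $P,Q\neq0$ are homogeneous of different degrees, then there is $e\in K^\times$ such that eventually $P^\phi_{\times e}\asymp Q^\phi_{\times e}$ \cite[13.0.3]{ADH}. This property of $e$ depends only on $ve$.
\item[(N3)] If $K$ has asymptotic integration and is a directed union of grounded $H$-subfields, then it is $\omega$-free. If moreover these subfields are spherically complete and $\partial K=K$, then $K$ is newtonian \cite[11.7.15, 15.0.1]{ADH}.
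\end{description}
Chapter 13 of \cite{ADH} assumes a small derivation and a monomial group. This is no restriction here: one can replace $\partial$ by some $\delta_\phi$, and $K$ is real closed.

\subsection{The main Theorem.}
\begin{defi}
A definable function on the cube $(-1,1)^{n+1}$ is \textsl{negligible} if it is $C^2$ and if some infinitesimal bounds the absolute values of all its partial derivatives of order $0$, $1$ and $2$. An [exponential] $H_T$-field is \textsl{closed} if it is Liouville closed, $\omega$-free, and satisfies:
\begin{description}
\item[(FP)] for every negligible $R$ and every active $\phi$, there is $z\prec1$ with
\[ z=R(z,\delta_\phi z,\ldots,\delta_\phi^nz). \]
\end{description}
\end{defi}
These conditions are expressed by first order axioms.

\begin{theo}\label{th:main}
\begin{enumerate}
\item The theory of closed [exponential] $H_T$-fields is the model companion of the theory of [exponential] $H_T$-fields.
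\item It has exactly two completions, according to whether the derivation is small or not.
\item In a model $K$, each subset of $C^n$ which is definable in the full language is definable in $C$, viewed as a model of $T$ [of $T^e$].
\item If $S\subseteq K$ is definable in the full language, then some interval $(f,+\infty)$ is contained in $S$ or disjoint from $S$.
\end{enumerate}
\end{theo}

\section{Transformations of differential equations.}\label{s:transf}
In this section $K$ is an $H$-field.

\subsection{Multiplicative conjugations and changes of derivation.}
\begin{lemma}\label{l:conj}
Let $\phi\ple\phi_0$ be active, and put $\delta=\delta_{\phi_0}$. Let $0<\mu\prec1$ with $\mu^\dagger\pge\phi_0$. Define the triangular matrix $(t_{ij})$ by $\delta^i(\mu W)=\sum_jt_{ij}\delta_\phi^jW$. For every $\eta$, its entries are $\ple\mu^{1-\eta}$, and those of its inverse are $\ple\mu^{-1-\eta}$.

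In particular $\delta^i\mu\ple\mu^{1-\eta}$. Moreover, if $A=\sum_{i\leq n} a_i\delta^i$ with $\max|a_i|\asymp1$, then $A(\mu W)$, written in the variables $\delta_\phi^jW$, has a coefficient $\pge\mu^{1+\eta}$.
\end{lemma}
\begin{proof}
Consider the ring of all $f$ such that $\mu^\eta f\ple1$ for every $\eta$. It contains $\cO$. It contains $\delta\mu/\mu$, because $\delta(\mu^\eta)\prec1$, and it contains $\phi_0/\phi$ by \eqref{eq:jam}. It is stable under $\delta$, since $\mu^\eta\delta f=\delta(\mu^\eta f)-\eta\mu^\eta f\,\delta\mu/\mu$. Hence it is stable under $\delta_\phi$. By induction, it contains the coefficients of $\mu^{-1}\delta^i(\mu W)$ in the $\delta_\phi^jW$, and those of $\mu\,\delta_\phi^j(X/\mu)$ in the $\delta^iX$. For the last assertion, recover the $a_i$ by means of the inverse matrix.
\end{proof}

\subsection{Exceptional values.}
The next lemma is a form of the finiteness of the exceptional values of \cite{ADH}. We include a proof.

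\begin{lemma}\label{l:exc}
Suppose that $K\ne C$ is ungrounded, and let $A\neq0$ be a linear differential operator of order at most $n$. There is a set of at most $n$ values such that, if $\mu\ne0$ and $v\mu$ is not in this set, then $A(\mu)\neq0$ and eventually
\[ A(\mu W)=A(\mu)\Big(W+\sum_{j\geq1}\epsilon_j\delta_\phi^jW\Big),\qquad \epsilon_j\prec1. \]
\end{lemma}
\begin{proof}
Let $U=g+\theta\cO$ with $\theta$ active. Write $A=\sum b_jX^j$, where $X=\theta^{-1}(\partial-g)$. Divide $A$ by a largest $b_j$ and reduce modulo $\co$. This gives a nonzero $p\in C[X]$, whose degree we call $d(U)$. Since $\delta_\theta\cO\subseteq\co$, the reduction $\cO[X]\to C[X]$ is a ring homomorphism.

Let $U_1=g_1+\theta_1\cO\subseteq U$ with $\theta_1$ active, and let $X_1$ be the associated operator. Put $\nu=\theta_1/\theta$ and $e=(g_1-g)/\theta$, and let $c$ be the residue of $e$. Then
\[ \nu^{j+1}X_1^{j+1}=(X-e-j\nu^\dagger/\theta)\,\nu^jX_1^j, \]
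and $\nu^\dagger/\theta\prec1$ by \eqref{eq:act}. So $\nu^jX_1^j$ is a monic element of $\cO[X]$ with reduction $(X-c)^j$. Thus $A=\sum\tilde b_j\nu^jX_1^j$, where the $\tilde b_j\in\cO$ reduce to the Taylor coefficients of $p$ at $c$. For $\nu\asymp1$, this shows that $d(U)$ depends only on $U$. For $\nu\prec1$, it shows that $d(U_1)$ is at most the multiplicity of $c$ as a root of $p$.

It follows that $\sum d(U_i)\leq d(U)\leq n$ for finitely many disjoint such balls $U_i\subseteq U$. Indeed, pass to the smallest ball containing them all, group them by residue class, and use induction on their number.

Call $v\mu$ exceptional if $d(\mu^\dagger+\phi\cO)>0$ for all active $\phi$. For finitely many $\mu$ with distinct values, these balls are eventually disjoint. So there are at most $n$ exceptional values. For any other value, eventually $d(\mu^\dagger+\phi\cO)=0$. This is the assertion, since here $X^j(\mu W)=\mu\delta_\phi^jW$.
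\end{proof}

\section{Nests and their equations.}\label{s:nests}
Let $E$ be an $H_T$-field. A \textsl{nest} in $E$ is a nonempty chain of balls $a+m\co_E$, $m>0$, with empty intersection. So $E$ is spherically complete exactly when it has no nest. A \textsl{limit} of the nest is an element $y$ of an extension with $y-a\prec m$ for all its balls. A limit has no best approximation in $E$. Conversely, if $y$ has no best approximation, then the balls with $y-a\prec m$ form a nest, \textsl{the nest of $y$}.

We realise types in a sufficiently saturated model $\U$ of $T$ with a $T$-convex valuation ring. It extends the fields under discussion, and it carries no derivation.

\subsection{The equation of a nest.}
This subsection is a variant of the construction in \cite{K3}. Fix a nest. A \textsl{frame} is a triple $B=(a,m,\phi)$ from $E$, where $m,\phi>0$, $\phi$ is active, and $a+m\co_E$ contains a ball of the nest. It defines affine coordinates $Z^B_j=Z_j^B(Y_0,\ldots,Y_j)$ on the space of jets, by
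\[ Z_j^B(y,y',\ldots,y^{(j)})=\delta_\phi^j\big((y-a)/m\big). \]
The coefficient of $Y_j$ in $Z_j^B$ is $1/(m\phi^j)$. Let $J_B^k$ be the definable convex box given by $|Z_j^B|\leq1$ for $j<k$, in the variables $Y_0,\ldots,Y_{k-1}$. It contains the jet of every $y$ with $y-a\prec m$.

For $B_1=(a_1,m_1,\phi_1)$, write $B_1\ll B$ if $m_1\prec m$ and $\phi_1\ple\phi$. Then $a_1-a\prec m$. Since $\delta_\phi\cO\subseteq\co$, each $Z_j^B$ is an affine function of $Z_0^{B_1},\ldots,Z_j^{B_1}$ all of whose coefficients are infinitesimal. In particular $J^k_{B_1}\subseteq J^k_B$. For any two frames, there is a third which is $\ll$ both. So the boxes $J_B^k$ define a partial $\cL$-type $\Pi_k$ over $E$, and its realisations satisfy $Z_j^B\prec1$ for all $B$ and $j<k$.

Call $\Pi_k$ \textsl{regular} if it is a complete type, and a realisation $q$ is independent over $E$ and generates an immediate extension $E\gen q$. In this case compactness gives the following \textsl{constancy property}. If $H$ is a function definable over $E$, there are a frame $B$, an element $c\in E$ and $\epsilon\in\co_E$ such that
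\begin{equation}\label{eq:const}
H\text{ is }C^2\text{ near }J_B^k,\qquad |H-c|\leq\epsilon|c|\ \text{ on }J_B^k.
\end{equation}

\begin{lemma}\label{l:dich}
Exactly one of the following holds.
\begin{enumerate}
\item Every $\Pi_k$ is regular. We then call the nest \emph{transcendental}.
\item For some $n\geq1$, $\Pi_n$ is regular, and there is a function $F$ definable over $E$ such that $\hat q=(q,F(q))$ realises $\Pi_{n+1}$ whenever $q$ realises $\Pi_n$. We then call the nest \emph{algebraic}, with \emph{equation} $G=Y_n-F(Y_0,\ldots,Y_{n-1})$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose that $\Pi_k$ is regular, which is trivial for $k=0$, and let $q$ realise it. The set $I_B=\{t:|Z_k^B(q,t)|\leq1\}$ is an interval with centre $c_B\in E\gen q$ and radius $m\phi^k$. If some element of $E\gen q$ lies in every $I_B$, we are in case 2, and $k\geq1$ because the nest has empty intersection.

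Otherwise the elements $t$ common to all $I_B$ realise a single cut over $E\gen q$, hence a single type. If $b\in E\gen q$, choose $B$ with $b\notin I_B$. Then $t-c_B\prec m\phi^k\ple t-b$. So $t$ has no best approximation, and $\Pi_{k+1}$ is regular by (V1).
\end{proof}

\begin{propo}\label{p:imm}
Every nest has a limit $\hat y$ in an immediate $H_T$-field extension $E'=E\dgen{\hat y}$, with $G(\hat y,\ldots,\hat y^{(n)})=0$ in the algebraic case.

Let $y$ be a limit in any $H_T$-field extension, satisfying $G=0$ in the algebraic case. Then $\hat y\mapsto y$ defines an isomorphism $E'\to E\dgen y$ over $E$. In particular, a nest is transcendental if and only if all its limits in $H_T$-field extensions have infinite order over $E$.
\end{propo}
\begin{proof}
The jets of a limit realise all the $\Pi_k$. This gives the uniqueness, the valuation being determined by \eqref{eq:const}.

For existence, consider first the algebraic case. Give $E'=E\gen q$ the $T$-derivation with $q_i'=q_{i+1}$ for $i<n-1$ and $q_{n-1}'=F(q)$. Put $\hat y=q_0$. We claim that if $h=H(q)\prec1$, then $h'\prec\phi_0$ for every active $\phi_0\in E$. By \eqref{eq:chain}, $h'=\dot H(q)$, where
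\[ \dot H=H^\partial+\sum_{i<n-1}Y_{i+1}\,\partial_iH+F\,\partial_{n-1}H. \]
Choose $B=(a,m,\phi)$ with $\phi\ple\phi_0$ such that \eqref{eq:chain} holds on $J_B^n$, and \eqref{eq:const} holds for $H$, $\dot H$ and $\partial_{n-1}H$. The box contains a segment of length $m\phi^{n-1}$ parallel to the last axis. So the mean value theorem gives $m\phi^{n-1}\partial_{n-1}H\prec1$.

Choose $B_1\ll B$ such that the graph of $F$ over $J_{B_1}^n$ lies in $J_B^{n+1}$. Let $u=(a_1,\ldots,a_1^{(n-1)})$ be the centre of $J^n_{B_1}$. Then $F(u)-a_1^{(n)}\ple m\phi^n$. Computing in $E$, we obtain
\[ h'\asymp\dot H(u)=H(u)'+\partial_{n-1}H(u)\big(F(u)-a_1^{(n)}\big)\prec\phi . \]
In the transcendental case take $E'=E\gen{q_0,q_1,\ldots}$ with $q_i'=q_{i+1}$. The claim is proved in the same way, with $\dot H=H^\partial+\sum Y_{i+1}\partial_iH$ and no correction term.

Now a nonzero $f\not\asymp1$ in $E'$ can be written $b(1+h)$ with $b\in E$ and $h\prec1$. The claim gives $f^\dagger\sim b^\dagger$. Hence $E'$ is an $H$-field with constant field $C_E$.
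\end{proof}

By Zorn's lemma we recover a theorem of Kaplan \cite{K3,K4}: every $H_T$-field has a spherically complete immediate $H_T$-field extension.

\subsection{The logarithmic nest.}
For the rest of Section \ref{s:nests}, $E$ is $\omega$-free. The balls $-\phi^\dagger+\phi\co_E$, for active $\phi>0$, form the \textsl{logarithmic nest}. For differential polynomials, the next two results are in \cite[Section 13.6]{ADH}.

\begin{theo}\label{th:log}
The logarithmic nest is transcendental.
\end{theo}
\begin{proof}
Suppose that it has an equation $G$, of order $n$. We use the frames $B_\phi=(-\phi^\dagger,\phi,\phi)$, which are eventually $\ll$ any given frame.

Identify an operator $\sum c_j\partial^j$ with the form $\sum c_j\,dY_j$. Let $\theta_0=dY_0$, and let $\theta_k$ be the form corresponding to
\[ (\partial+kY)\cdots(\partial+2Y)(\partial+Y). \]
Its coefficients are integer polynomials in $Y_0,\ldots,Y_{k-1}$, and that of $dY_k$ is $1$. If $Y=-\phi^\dagger+\phi Z$, then $(\partial+kY)\circ\phi^k=\phi^{k+1}(\delta_\phi+kZ)$. Hence $\theta_k=\phi^{k+1}\tilde\theta_k$, where $\tilde\theta_k$ is the same expression in the coordinates $Z_j$ of $B_\phi$.

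Write $dG=\sum_{k\leq n}A_k\theta_k$. The $A_k$ are definable functions of $Y_0,\ldots,Y_{n-1}$, and $A_n=1$. Let $c_k\in E$ be given by \eqref{eq:const} for $A_k$.

If $j<k$ and $c_jc_k\neq0$, then $|c_k\phi^{k+1}/c_j\phi^{j+1}|=(\phi/g)^{k-j}$ for a fixed $g\in E^{>0}$. If $g$ is active, then $\phi/g$ is eventually bounded by a fixed infinitesimal, since $E$ is ungrounded. If $g$ is inactive, then $g\asymp f'$ with $0<f\prec1$, and $g\asymp f^{1/2}(f^{1/2})'\prec f^{1/2}\phi$ for all active $\phi$. So there are an index $k$ and $0<\epsilon\prec1$ in $E$, \textsl{both independent of $\phi$}, such that eventually
\begin{equation}\label{eq:dom}
\frac{dG}{c_k\phi^{k+1}}=\tilde\theta_k+\sum_j e_j\,dZ_j,\qquad e_j\ple\epsilon\ \text{ on the cube }[-1,1]^{n+1}.
\end{equation}

\textsl{Suppose that $k\geq2$.} On the plane where $Z_0=s$, $Z_{k-1}=t$ and the other coordinates vanish, we have
\[ \tilde\theta_k=\tfrac{k(k+1)}2\,s\,dt+(t+p(s))\,ds,\qquad p\in\mathbb Z[s]. \]
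The integral of this polynomial form around the unit square is $\frac{k(k+1)}2-1\neq0$. By \eqref{eq:dom} and the mean value theorem, the increment of $G/(c_k\phi^{k+1})$ along each side differs from the integral along that side by an infinitesimal. The four increments have sum $0$, a contradiction.

\textsl{Suppose that $k\leq1$.} Then $\theta_k=dW_k$, where $W_0=Y_0$ and $W_1=Y_1+Y_0^2/2=-\omega/2$. Fix $\phi\ple\epsilon^\dagger$ satisfying \eqref{eq:dom}. Apply the mean value theorem to $G/c_k-W_k$, between $\hat q$ and the centre of the cube. Since $G(\hat q)=0$, we get $f\in E$ with $W_k(\hat q)-f\ple\epsilon\phi^{k+1}$. By \eqref{eq:jam}, this difference is $\prec\phi_1^{k+1}$ for every active $\phi_1\in E$. On the other hand, $\hat q$ realises $\Pi_{n+1}$, so that
\[ W_0(\hat q)+\phi_1^\dagger\prec\phi_1,\qquad -2W_1(\hat q)-\omega(-\phi_1^\dagger)\prec\phi_1^2, \]
using \eqref{eq:omega}. Thus either $f$ lies in all the balls $-\phi_1^\dagger+\phi_1\co_E$, or $-2f$ lies in all the balls $\omega(-\phi_1^\dagger)+\phi_1^2\co_E$. Both contradict $\omega$-freeness.
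\end{proof}

\begin{coro}\label{cor:free}
Let $K$ be an $H_T$-field extension of $E$ whose elements all have finite order over $E$. Then $E$ is coinitial in $K$, and $K$ is $\omega$-free.
\end{coro}
\begin{proof}
If an active $\gamma\in K$ were $\prec$ all active elements of $E$, then $-\gamma^\dagger$ would be a limit of the logarithmic nest, by \eqref{eq:act}. It would have infinite order.

Suppose that $w\in K$ satisfies $w-\omega(-\phi^\dagger)\prec\phi^2$ for all active $\phi\in E$. Let $t_0\in\U$ realise $\Pi_1$. Define $t_1,t_2,\ldots$ by requiring that the $j$-th derivative of the differential polynomial $\omega(Y)$ takes the value $w^{(j)}$ at $(t_0,\ldots,t_{j+1})$. By \eqref{eq:omega}, the coordinates of $(t_j)$ in the frame $B_\phi$ satisfy
\[ 2Z_{j+1}+\sum_i\tbinom jiZ_iZ_{j-i}=-\delta_\phi^j\big((w-\omega(-\phi^\dagger))/\phi^2\big)\prec1 . \]
By induction they are all infinitesimal. So $(t_j)$ realises every $\Pi_k$, and it is independent over $E$. But it lies in $E\dgen w\gen{t_0}$, which has finite rank over $E$.
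\end{proof}

\subsection{Reducing to a fixed point equation.}
\begin{theo}\label{th:solve}
Let $G$ be the equation of an algebraic nest in $E$. Then every closed $H_T$-field $K\supseteq E$ contains a limit $y$ of the nest with $G(y,\ldots,y^{(n)})=0$.
\end{theo}
\begin{proof}
The field $E'=E\gen q$ of Proposition \ref{p:imm} is $\omega$-free by Corollary \ref{cor:free}. The partial derivatives of $G$ depend only on $Y_0,\ldots,Y_{n-1}$, so \eqref{eq:const} applies to them. Consider the differential polynomials over $E'$
\[ L=\sum_i\partial_iG(q)\,Y^{(i)}\neq0,\qquad Q=\tfrac12\sum_{i,j}\partial_i\partial_jG(q)\,Y^{(i)}Y^{(j)}. \]

\noindent\textbf{First step.} \textsl{There is $e\in E^{>0}$ such that $e\succ m$ for some frame $(a,m,\phi)$, and eventually $Q^\phi_{\times e}\ple L^\phi_{\times e}$.}

This is clear if $Q=0$. Otherwise take $e$ from (N2), so that eventually $Q^\phi_{\times e}\asymp L^\phi_{\times e}$. We may take $e\in E^{>0}$, as $E'$ is immediate over $E$. Suppose that $e\ple m$ for all frames. Then $e\prec m$ for all frames.

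Take an active $\phi\in E$ small enough for (N1) and (N2). In the linear coordinates $X_j=\delta_\phi^j(Y/e)$, the polynomial $(L+Q)^\phi_{\times e}$ is the Taylor polynomial of degree two of $G$ at $\hat q$. Its dominant part has nonzero terms of degrees one and two. By (N1) it is therefore
\[ g\,(c_1+c_2X_0)X_j,\qquad\text{with } j\in\{0,1\}\text{ and }c_1,c_2\in C_E^\times. \]
So the function $H=\partial G/\partial X_j$, which is definable over $E$, satisfies
\[ H(q)\asymp\frac{\partial H}{\partial X_0}(q)\asymp g. \]
The direction $\partial/\partial X_0$ is the jet of $e$. Put $u=(e,\ldots,e^{(n-1)})$. Since $e\prec m$ for all frames, all points $q+su$ with $0\leq s\leq1$ realise $\Pi_n$. By \eqref{eq:const}, $H(q+u)-H(q)\prec g$, while $\partial H/\partial X_0\asymp g$ on the whole segment. This contradicts the mean value theorem.

\medskip
\noindent\textbf{Second step.} \textsl{Given any frame, there are a frame $(a,m,\phi)$ which is $\ll$ it, and a solution $y\in K$ of $G=0$ with $y-a\prec m$.}

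Fix a frame $(a_0,m_0,\phi_0)$ with $m_0\prec e$, $\phi_0\ple(m_0/e)^\dagger$ and $Q^{\phi_0}_{\times e}\ple L^{\phi_0}_{\times e}$. Put $\delta=\delta_{\phi_0}$, and use the coordinates $X_j=\delta^j(Y/e)$. Let $P$ be a multiple of $G$ by an element of $E^\times$, such that $\max_j|\partial P/\partial X_j|\asymp1$ at $q$. Since $\Pi_n$ is complete, there are a frame $B_1\ll(a_0,m_0,\phi_0)$ and a constant $c>0$ such that
\begin{equation}\label{eq:bounds}
c^{-1}\leq\max_j\Big|\frac{\partial P}{\partial X_j}\Big|\leq c,\qquad
\Big|\frac{\partial^2P}{\partial X_i\partial X_j}\Big|\leq c\qquad\text{on }J_{B_1}^{n+1},
\end{equation}
and $P$ is $C^2$ near this box. Let $A=\sum_j\frac{\partial P}{\partial X_j}(q)\,\delta^j$.

Choose a frame $B=(a,m,\phi)$ which is $\ll B_1$ and $\ll$ the given frame, such that the formula of Lemma \ref{l:exc} holds for $A$, $\mu=m/e$ and $\phi$. This is possible because only finitely many values of $m$ are excluded. We have $\mu^\dagger\pge\phi_0$, so Lemma \ref{l:conj} gives $A(\mu)\pge\mu^{5/4}$. Take $g\in E$ with $g\sim A(\mu)$, and regard
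\[ R=Z_0^B-P/g \]
as a function of the coordinates $Z^B$ on the cube. It is definable over $E$. The coordinates $X$ are affine functions of $Z^B$ with matrix $(t_{ij})$, and $t_{ij}\ple\mu^{3/4}$. By \eqref{eq:bounds}, the second derivatives of $R$ are uniformly $\ple\mu^{3/2}/g\ple\mu^{1/4}$. At $\hat q$, the value and the gradient of $R$ are infinitesimal. Hence $R$ is negligible. Now (FP) gives $z\prec1$ in $K$ such that $y=a+mz$ solves $G=0$.

\medskip
\noindent\textbf{Third step.} We conclude by a count of the kind used in \cite[Section 14.3]{ADH}. Suppose that none of these solutions is a limit. Then we can choose frames $B_1\gg B^{(0)}\gg\cdots\gg B^{(n+1)}$, with $B^{(k)}=(a^{[k]},m^{[k]},\phi^{[k]})$, and solutions $y_k$, such that
\[ y_k-a^{[k]}\prec m^{[k]}\quad(k\leq n+1),\qquad y_k-a^{[k+1]}\pge m^{[k+1]}\quad(k\leq n). \]
The $n+1$ elements $\mu_k=|y_k-y_{n+1}|/e$, $k\leq n$, have distinct values and are $\prec m_0/e$. Let $A_1\in K[\delta]$ be the linear part of $P$ at the jet of $y_{n+1}$. By \eqref{eq:bounds} and Lemmas \ref{l:conj} and \ref{l:exc}, applied in $K$, we have $A_1(\mu_k)\pge\mu_k^{5/4}$ for some $k$. But $P$ vanishes at the jets of $y_k$ and $y_{n+1}$. So Taylor's formula on $J^{n+1}_{B_1}$ gives $A_1(\mu_k)\ple\mu_k^{3/2}$, a contradiction.
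\end{proof}

\section{Existence of closed fields.}\label{s:exist}
\subsection{Solving the fixed point equations.}
The following extends \cite[15.0.1]{ADH} to definable equations.

\begin{propo}\label{p:FP}
A Liouville closed $H_T$-field $K$ which is a directed union of spherically complete grounded $H_T$-subfields is closed.
\end{propo}
\begin{proof}
By (N3), $K$ is $\omega$-free and newtonian. Let $R$ be negligible, with derivatives of order at most two $\ple\epsilon$, where $0<\epsilon\prec1$. Let $\phi$ be active. If $\phi_1\prec\phi$ is active, each $\delta_\phi^j$ with $j\geq1$ is a combination of the $\delta_{\phi_1}^i$ with infinitesimal coefficients. So we may assume $\phi\prec\epsilon^\dagger$. Put $\delta=\delta_\phi$.

For $z\prec1$ put $P(z)=z-R(z,\ldots,\delta^nz)$, and suppose that $P$ has no zero. Let $A_z=\sum a_j(z)\delta^j$ be the linear part of $P$ at $z$, and let $p_z(X)=\sum a_j(z)X^j$. We have $a_0(z)\sim1$ and $a_j(z)\prec1$ for $j\geq1$.

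For $0\neq h\ple\epsilon$ put $u_h=\delta h/h$. Then $u_h\succ1$ and $\delta u_h\prec u_h^2$, so $\delta^jh\sim hu_h^j$ by induction. Put
\[ N_z(h)=\max_j|a_j(z)u_h^j|,\qquad \|h\|_z=\max_j|a_j(z)\delta^jh|\asymp hN_z(h). \]
By \eqref{eq:hop}, $h_1\prec h_2$ is equivalent to $\|h_1\|_z\prec\|h_2\|_z$. Moreover $1\ple N_z(h)\ple u_h^n$, and $u_h^\dagger\prec h^\dagger$ by \eqref{eq:act}. Therefore
\begin{equation}\label{eq:u}
f\asymp N_z(h)\ \Rightarrow\ u_{h/f}\sim u_h .
\end{equation}
Call $h$ \textsl{resonant} for $z$ if $p_z(u_h)\prec N_z(h)$. Factoring $p_z$ over the algebraic closure of $K$, we see that $u_h$ is then $\sim$ a root of $p_z$.

From now on we consider only $z$ with $P(z)\ple\epsilon$, such as $z=0$. Put $r=P(z)$, $s=s(z)=|r|/N_z(r)$ and $U(z)=z+s\cO$. Then $s\ple r$, and $\|s\|_z\asymp r$ by \eqref{eq:u}. Let $w=z+h\in U(z)$. Taylor's formula and Lemma \ref{l:conj} give
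\[ P(w)-r-A_zh\ple s^{3/2},\qquad a_j(w)-a_j(z)\ple s^{3/4}. \]
Hence $P(w)\ple r$ and $\|s\|_w\asymp r$. Comparing with $\|s(w)\|_w\asymp P(w)$, we get $U(w)\subseteq U(z)$, and the inclusion is strict if $P(w)\prec r$.

\medskip
\noindent\textbf{Claim.} \textsl{Each $U(z)$ contains some $w$ such that $P(w)$ is resonant for $w$.}

Take a spherically complete $H_T$-subfield $M$ containing $z$, $\phi$ and the parameters of $R$. By Zorn's lemma there is a minimal ball among the $U(w)$, $w\in M\cap U(z)$. Suppose that $P(w)$ is not resonant for $w$. Then $h=-P(w)/p_w(u_{P(w)})$ lies in $M$, and $h\asymp s(w)$. By \eqref{eq:u}, $A_wh\sim-P(w)$. So $P(w+h)\prec P(w)$, contradicting minimality. The Claim follows.

\medskip
Given such a $w$, put $r=P(w)$ and $\mu=|r|^{7/8}$. By Lemma \ref{l:conj}, the dominant part of $A_w(\mu Y)+r$ eventually has degree one. As $K$ is newtonian, there is $h\ple\mu$ with $A_wh=-r$. Then $P(w+h)\ple|r|^{3/2}$. Apply the Claim to $w+h$, and repeat. We obtain $w_0,\ldots,w_n$ such that $r_i=P(w_i)$ is resonant for $w_i$, and
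\[ r_{i+1}\ple|r_i|^{3/2},\qquad w_{i+1}-w_i\ple|r_i|^{7/8}. \]
By Lemma \ref{l:conj}, $(a_j(w_n)-a_j(w_i))u_{r_i}^j\prec1$. So every $r_i$ is resonant for $w_n$. Finally $r_{i+1}^\dagger<\frac54r_i^\dagger<0$ by \eqref{eq:hop}, so no two of the $u_{r_i}$ are equivalent for $\sim$. The nonzero polynomial $p_{w_n}$, of degree at most $n$, thus has $n+1$ roots. This is absurd.
\end{proof}

\begin{coro}\label{cor:T}
$\T_{\an}$ and $\T_{\an,\exp}$ are closed.
\end{coro}
\begin{proof}
The field $\T$ is Liouville closed. It is an increasing union of grounded $H$-subfields which are full Hahn fields over $\R$ with divisible monomial groups \cite[Appendix A]{ADH}. These are spherically complete, and they are submodels for $T_{\an}$ \cite{DMM94}.
\end{proof}

\subsection{Closed extensions.}
\begin{lemma}\label{l:gap}
Let $M$ be an $H_T$-field with asymptotic integration. Let $\gamma>0$ lie in an $H_T$-field extension, with $\gamma^\dagger\in M$. Suppose that $\gamma\prec b$ for all active $b\in M$, and $\gamma\succ b$ for all inactive $b\in M$. Then $M\gen\gamma$ is an $H_T$-field with constant field $C_M$. Each of its infinite elements dominates an infinite element of $M$.
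\end{lemma}
\begin{proof}
The first assertion follows from (V2). Each new value is that of some $(\gamma/b)^c$, with $b\in M^{>0}$ and $c\in\Lambda^\times$. If $b$ is active, then $\gamma/b\prec\phi/b\prec1$ for an active $\phi\prec b$ in $M$. If not, then $b\asymp g'$ with $0<g\prec1$ in $M$, and $\gamma\succ(g^{1/2})'$ gives $\gamma/b\succ g^{-1/2}\succ1$.
\end{proof}

\begin{lemma}\label{l:tower}
Let $D$ be an $H_T$-subfield of a Liouville closed $H_T$-field $K$. Let $\ell_0\in K$ be positive, infinite, and $\prec$ all infinite elements of $D$, with $\ell_0'\in D[\ell_0]$. Choose $\ell_{k+1}\in K$ with $\ell_{k+1}'=\ell_k^\dagger$. Then each $D_k=D\gen{\ell_0,\ldots,\ell_k}$ is a grounded $H_T$-field with constant field $C_D$, and $\bigcup D_k$ is $\omega$-free. The isomorphism type of $(\bigcup D_k,(\ell_k))$ over $D$ depends only on the polynomial expressing $\ell_0'$.
\end{lemma}
\begin{proof}
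Put $D_{-1}=D$. Suppose that $\ell_k$ is positive, infinite, and $\prec$ all infinite elements of $D_{k-1}$. This determines its cut. By (V2), the residue field does not grow, and each infinite element of $D_k$ dominates some $\ell_k^c$ with $c\in\Lambda^{>0}$. So $\ell_k^\dagger$ is a smallest active element of $D_k$. By \eqref{eq:hop}, $\ell_{k+1}$ is positive, infinite and $\prec$ all these $\ell_k^c$, so the induction continues. The union has asymptotic integration, and (N3) applies.
\end{proof}

\begin{propo}\label{p:ext}
Every [exponential] $H_T$-field $E$ has a closed [exponential] extension with the same constant field.
\end{propo}
\begin{proof}
Every $H_T$-field has a Liouville closed $H_T$-field extension with the same constant field \cite{K4}. Let $K_0$ be such an extension of $E$. Let $M$ be a spherically complete immediate extension of $K_0$, and let $N\supseteq M$ be Liouville closed with the same constants.

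Take $\lambda\in M$ with $\lambda+\phi^\dagger\prec\phi$ for all active $\phi\in M$, and $\gamma\in N^{>0}$ with $\gamma^\dagger=-\lambda$. For nonzero $g\not\asymp1$ in $M$,
\[ (\gamma/g')^\dagger=-(\lambda+g^{\dagger\dagger})-g^\dagger\sim-g^\dagger. \]
So $\gamma\prec g'$ if $g\succ1$, and $\gamma\succ g'$ if $g\prec1$. Thus Lemma \ref{l:gap} applies. Take $\ell\not\asymp1$ in $N$ with $\ell'=\gamma$. By \eqref{eq:hop}, one of $\ell$ and $-1/\ell$ can serve as $\ell_0$ in Lemma \ref{l:tower}, over $M\gen\gamma$. Hence $M\gen{\gamma,\ell}$ is grounded, and so is a spherically complete immediate extension of it. Extend the latter to a Liouville closed $K_1$ with the same constants, and repeat. The union $K=\bigcup K_i$ is closed by Proposition \ref{p:FP}.

In the exponential case, choose $t_i\in K^{>0}$ whose values form a $\Lambda$-basis of $\Gamma_K/\Gamma_E$, and $u_i\in K$ with $u_i'=t_i^\dagger$. Write $f\in K^{>0}$ as $a(1+h)\prod t_i^{c_i}$, with $a\in E^{>0}$ and $h\prec1$, and put
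\[ \log f=\log a+\log(1+h)+\sum c_iu_i, \]
the middle term being the restricted logarithm. This map is well defined and $\Lambda$-linear. It extends the restricted logarithm, and $(\log f)'=f^\dagger$. If $f\succ1$, then $\log f$ is positive, infinite and $\prec f^\eta$ for all $\eta$, by \eqref{eq:hop}. So $\log$ is increasing, and the growth axiom holds for infinite elements. For finite elements this axiom follows from the strict inequality in $C_E$. Given $g\in K$, solve $f^\dagger=g'$ and multiply $f$ by a constant to get $\log f=g$. Thus $K$ becomes a model of $T^e$.
\end{proof}

\section{Proof of the Theorems \ref{th:main} and \ref{th:B}}\label{s:proof}
\subsection{The main lemma.}
A \textsl{base} of a closed field is an $\omega$-free $H_T$-subfield $E$ [such that $\log E^{>0}\subseteq E$ and $\exp C_E\subseteq C_E$]. [Embeddings of bases are required to commute with $\log$.] The use of subfields closed under $\log$ goes back to Ressayre; see \cite{DMM94,K4}.

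\begin{remark}\label{r:log}
In the exponential case, let $E$ be an $H_T$-subfield closed under $\log$, and let $E_1\supseteq E$ be one with the same constants. Suppose that $\Gamma_{E_1}$ is spanned over $\Gamma_E$ by the values of elements $t_i>0$ with $\log t_i\in E_1$. Each positive element of $E_1$ has the form $a(1+h)\prod t_i^{c_i}$ with $a\in E$ and $h\prec1$. So $E_1$ is closed under $\log$, and an embedding commutes with $\log$ once it does so on $E$ and on the $t_i$. In particular, immediate extensions need no verification.
\end{remark}

\begin{lemma}\label{l:const}
Let $E$ be a common base of $K$ and $K^*$. Let $C_1$ be a model of $T$ [of $T^e$] between $C_E$ and $C_K$, and let $j:C_1\to C_{K^*}$ be an embedding over $C_E$. Then $E\gen{C_1}$ is a base with constant field $C_1$, and $j$ extends to an embedding of it over $E$.
\end{lemma}
\begin{proof}
Let $c\in C_1\setminus C_E$. Since $\cO_E=C_E+\co_E$, the elements $c$ and $jc$ realise the same cut over $E$. By (V2), $E\gen c$ has value group $\Gamma_E$, and $C_E\gen c$ maps onto its residue field. The same holds for $jc$. So $E\gen c$ and $E\gen{jc}$ are $H_T$-subfields. The $\cL$-isomorphism between them commutes with $\partial$, and hence preserves $\ple$. Adjoin all of $C_1$ in this way, and apply Corollary \ref{cor:free}. [Positive elements of $E\gen{C_1}$ have the form $ac(1+h)$ with $a\in E$, $c\in C_1$ and $h\prec1$. This takes care of $\log$.]
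\end{proof}

\begin{lemma}[Main lemma]\label{l:main}
Let $E$ be a common base of closed [exponential] $H_T$-fields $K$ and $K^*$, where $K^*$ is $|K|^+$-saturated. Then $K$ embeds into $K^*$ over $E$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{th:main}]
Let $E\subseteq K$ both be closed, and let $K^*$ be a $|K|^+$-saturated elementary extension of $E$. The main lemma shows that $E$ is existentially closed in $K$. Robinson's test gives model completeness, and Proposition \ref{p:ext} completes the proof of 1. The embedding in the main lemma is therefore elementary. It follows that \textsl{every isomorphism between bases of closed fields is an elementary map}.

For 2, take $x\not\asymp1$ in $K$ with $x'=1$. If $x\succ1$, the derivation is small, and we put $\ell_0=x$. If $x\prec1$, it is not small, and $\ell_0=-1/x$ satisfies $\ell_0'=\ell_0^2$. Lemma \ref{l:tower} with $D=C_K$ [and $\ell_{k+1}=\log\ell_k$] gives a base. It embeds into every sufficiently saturated closed field of the same kind, because $T$ [$T^e$] is complete. Both kinds occur: for $\ell>C_K$, replace $\partial$ by $\partial/\ell'$ or by $\ell^2\partial/\ell'$.

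For 3, consider two tuples of constants in an elementary extension of $K$, with the same type over $C_K$ for $T$ [for $T^e$]. By Lemma \ref{l:const}, an isomorphism of bases over $K$ sends one to the other. So they have the same type over $K$ in the full language, and compactness gives 3.

For 4, let $y>K$ in an elementary extension. Then $y^\dagger>a^\dagger$ for all $a\in K^\times$, that is, $y^\dagger>K$. So $y$ has an infinite expansion over $K$ in the sense of Definition \ref{d:exp} below, with all $a_k=0$. By Proposition \ref{p:exp}, all such $y$ have the same type over $K$. Compactness gives 4.
\end{proof}

\subsection{Elements with an infinite expansion.}
Here $E$ is a Liouville closed base of a closed field $K$.

\begin{defi}\label{d:exp}
An element $y\in K$ has an \textsl{infinite expansion} over $E$ if there are $a_0,a_1,\ldots\in E$ such that the elements
\[ h_0=y-a_0,\qquad h_{k+1}=h_k^\dagger-a_{k+1} \]
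are nonzero, $vh_k\notin\Gamma_E$, and each $h_{k+1}$ dominates an active element of $E$.
\end{defi}

\begin{lemma}\label{l:exp}
Let $K_1\subseteq K$ be an $H_T$-field extension of $E$ with the same constants, in which $E$ is coinitial. Suppose that each element of $K_1$ has a best approximation in $E$. Then each $y\in K_1\setminus E$ has an infinite expansion.
\end{lemma}
\begin{proof}
Take best approximations for the $a_k$. The residue fields agree, so $h_k\notin E$ implies $vh_k\notin\Gamma_E$. Then $h_k^\dagger-b^\dagger=(h_k/b)^\dagger$ is active for every $b\in E^\times$. Every element of $E$ is some $b^\dagger$. So $h_{k+1}$ is active and is not in $E$.
\end{proof}

\begin{propo}\label{p:exp}
Let $y$ have an infinite expansion over $E$. Then $y$ has infinite order over $E$. Suppose that $E$ is also a base of $K^*$, and that $y^*\in K^*$ realises the same cut over $E$ as $y$. Then some base of $K$ containing $E$ and $y$ embeds into $K^*$ over $E$, with $y\mapsto y^*$.
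\end{propo}
\begin{proof}
The first step adapts \cite[Section 16.1]{ADH}. The others concern only the exponential case.

\medskip
\noindent\textbf{First step.} Define $h_k^*$ from $y^*$ with the same $a_k$. For $a\in E^\times$ we have $(h_k/a)^\dagger\pge h_{k+1}\succ g^\dagger$ for some infinite $g\in E$. So $h_k\succ ag$ or $h_k\prec a/g$. If $h_k^*$ realises the same cut as $h_k$, then $h_k^*\succ a$ or $h_k^*\prec a$ accordingly. Hence $(h_k^*)^\dagger-a^\dagger$ and $h_k^\dagger-a^\dagger$ have the same sign, and $h_{k+1}^*$ realises the same cut as $h_{k+1}$. By induction $y^*$ has an infinite expansion, with the same cuts.

Choose $b_k\in E^{>0}$ with $b_k^\dagger=a_{k+1}$, and put $g_k=|h_k|/b_k$. Then $g_k^\dagger=h_{k+1}$. If $\phi\ple h_{k+1}$ is active in $E$, then \eqref{eq:act} gives
\[ h_{k+2}\ple h_{k+1}^\dagger-\phi^\dagger\prec h_{k+1}. \]
Consider a finite product $f=a\prod_{k\geq j}g_k^{c_k}$, with $a\in E^{>0}$, $c_k\in\Lambda$ and $c_j\neq0$. Then $f^\dagger\sim a^\dagger+c_jh_{j+1}\pge h_{j+1}$. So $f\not\asymp1$, and $f\succ1$ if and only if the corresponding $f^*$ is $\succ1$.

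By (V2) and induction, $E_N=E\gen{g_0,\ldots,g_N}$ has the residue field of $E$ and the value group $\Gamma_E\oplus\bigoplus_{k\leq N}\Lambda vg_k$, and it embeds into $K^*$ by $g_k\mapsto g_k^*$. The union $D=\bigcup E_N=E\dgen y$ has infinite rank. The embedding commutes with $\partial$, and $E$ is coinitial in $D$.

The field $D$ is $\omega$-free. Otherwise some $w\in E_N$ would be a limit of a nest in $E$. By (V1), $E\gen w$ would have value group $\Gamma_E$. As $E_N$ has rank $N$ over $E\gen w$, this contradicts (V2). The non exponential case is now proved.

\medskip
\noindent\textbf{Second step.} Put $u_k=\log g_k$, so that $u_k'=h_{k+1}$. Put $D_k=D\gen{u_0,\ldots,u_{k-1}}$. Consider the following statement, where sums are finite and $c_j\in C_E$:
\begin{description}
\item[$(I_k)$] if $b\in D_k$ and $b'-\sum_{j\geq k}c_jh_{j+1}$ is inactive, then all $c_j$ vanish.
\end{description}
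We prove $(I_0)$ by induction on an integer $N\geq-1$ such that $b\in E_N$ and $c_j=0$ for $j>N$, where $E_{-1}=E$. Let $N\geq0$, and write $b=H(g_N)$ with $H(Y)$ definable over $E_{N-1}$. By the chain rule, the inactive element has the form
\[ e+\big(g_NH_Y(g_N)-c_N\big)h_{N+1},\qquad e\in E_N. \]
Now $h_{N+1}$ is active and $vh_{N+1}\notin\Gamma_{E_N}$. So $g_NH_Y(g_N)-c_N\prec1$.

All points of $[g_N,2g_N]$ in $E_N$ have the same type over $E_{N-1}$. They satisfy the same asymptotic relations, because the valuation ring is the convex hull of $C_E$. By the mean value theorem, $H(2g_N)-H(g_N)$ is $\asymp1$ if $c_N\neq0$, and is $\prec1$ if $c_N=0$.

If $b\in E_{N-1}$, then $H$ is constant on this interval, so $c_N=0$. Otherwise $E_{N-1}\gen b=E_N$. By (V1) there are then $b_0,e_0\in E_{N-1}$ and $c\in\Lambda^\times$ with $b-b_0\sim e_0g_N^c$. Hence
\[ H(2g_N)-H(g_N)\sim(2^c-1)e_0g_N^c\not\asymp1. \]
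So $c_N=0$ and $b-b_0\prec1$. We replace $b$ by $b_0$ and apply the induction hypothesis.

\medskip
\noindent\textbf{Third step.} Suppose that $D_k$ is immediate over $D$, that it satisfies $(I_k)$, and that the embedding extends to it with $u_j\mapsto u_j^*=\log g_j^*$ for $j<k$. By Corollary \ref{cor:free}, $D_k$ is $\omega$-free. Put $u=u_k$ and $s=h_{k+1}$.

For $b\in D_k$, the element $s-b'$ is active by $(I_k)$. So it is $\sim g'$ for some infinite $g\in D_k$. Then $u-b\sim g$, and likewise $u^*-b^*\sim g^*$. Thus $u$ and $u^*$ realise corresponding cuts and have no best approximation. By (V1), $D_{k+1}$ is immediate over $D_k$, and the embedding extends to it.

To prove $(I_{k+1})$, let $b=H(u)$ with $H$ definable over $D_k$. Let $t=\sum_{j>k}c_jh_{j+1}$, and suppose that $d=b'-t$ is inactive. Put $\Delta=H^\partial+sH_Y-t$ and $w=H_Y(u)$. By \eqref{eq:chain}, $\Delta(u)=d$ and $\Delta_Y(u)=w'$. Choose $c\in C_E$ with $w-c\not\asymp1$.

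Apply \eqref{eq:const} to the nest of $u$ and to the functions $H$, $\Delta$, $\Delta_Y$ and $H_Y-c$. We get an interval $[a-m,a+m]$ containing $u$, with $a,m\in D_k$. The mean value theorem for $\Delta$ gives $mw'\ple d$. If $w\neq c$, then $w'/(w-c)$ is active, hence $\succ d$. So in all cases $m(w-c)\prec1$. The mean value theorem for $H-cY$ now gives $b-cu-b_0\prec1$, where $b_0=H(a)-ca\in D_k$. Hence $b_0'+cs-t$ is inactive, and $(I_k)$ shows that all $c_j$ vanish.

The union of the $D_k$ is $\omega$-free. By Remark \ref{r:log} it is a base, and its embedding commutes with $\log$.
\end{proof}

\subsection{Proof of the main lemma.}
By model completeness of $T$ [of $T^e$] and saturation, $C_K$ embeds into $C_{K^*}$ over $C_E$. By Lemma \ref{l:const} we may assume $C_E=C_K$. By Zorn's lemma we may assume that no larger base of $K$ embeds into $K^*$ over $E$. We show that $E=K$, using Remark \ref{r:log} without further mention.

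\medskip
\noindent\textbf{First step.} \textsl{Every nest in $E$ is transcendental.} An algebraic nest has limits solving its equation in both $K$ and $K^*$, by Theorem \ref{th:solve}. By Proposition \ref{p:imm} they generate isomorphic immediate extensions. These are $\omega$-free by Corollary \ref{cor:free}, which contradicts maximality.

Consequently, each $y\in K\setminus E$ of finite order over $E$ has a best approximation $b$, and $v(y-b)\notin\Gamma_E$.

\medskip
\noindent\textbf{Second step.} \textsl{$E$ is Liouville closed.} Suppose that $y\in K\setminus E$ and $y'\in E$. With $b$ as above, $(y-b)'\sim g'$ for some $g\not\asymp1$ in $E$. So $y-b\sim g$, a contradiction. Hence $\partial E=E$.

Let $f=g'$ with $g\in E$. Take positive $y\in K$ and $y^*\in K^*$ with logarithmic derivative $f$ [namely $\exp g$ in each field]. Suppose that $y\notin E$, and let $b$ be a best approximation. If $vy\in\Gamma_E$, then $h=(y-b)/b\prec1$ and $h'\sim f-b^\dagger\in E$. As before this gives $vh\in\Gamma_E$, which is false.

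So $vy\notin\Gamma_E$, and $f-a^\dagger$ is active for every $a\in E^\times$. Its sign decides whether $y\succ a$ or $y\prec a$, and likewise for $y^*$. By (V2) and Corollary \ref{cor:free}, $E\gen y$ and $E\gen{y^*}$ are isomorphic bases, a contradiction.

\medskip
\noindent\textbf{Third step.} \textsl{$E$ is coinitial in $K$.} Otherwise there is $\ell>C_K$ in $K$ such that $\gamma=\ell^\dagger$ is $\prec$ all active elements of $E$. By saturation, $K^*$ contains elements $\ell^*$, $\gamma^*$ with the same properties. By \eqref{eq:act}, $-\gamma^\dagger$ and $-(\gamma^*)^\dagger$ are limits of the logarithmic nest. By Theorem \ref{th:log} they generate isomorphic immediate extensions. In the non exponential case, put $E_1=E\dgen{\gamma^\dagger}$.

In the exponential case, put $u=\log\gamma$ and $u^*=\log\gamma^*$. Given $a\in E$, choose an active $\phi\in E$ with $\phi^\dagger-a'\pge\phi$. Then $(u-a)'\sim\phi^\dagger-a'\sim g'$ for some infinite $g\in E$. So $u-a\sim g$, and likewise $u^*-a\sim g$. Thus $u$ and $u^*$ have the same nest. Any limit $\tilde u$ of this nest also satisfies $\tilde u-a\sim g$. Taking $a=\log\phi_1$, with $\phi_1>0$ active in $E$, we get
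\[ \tilde u'-\phi_1^\dagger\sim g'\sim\gamma^\dagger-\phi_1^\dagger\prec\phi_1. \]
So $\tilde u$ has infinite order by Theorem \ref{th:log}, and the nest is transcendental. We put $E_1=E\dgen u$, an immediate extension isomorphic to $E\dgen{u^*}$.

In both cases, $\gamma$ and $\gamma^*$ realise corresponding cuts over $E_1$: they lie above the inactive elements and below the positive active ones. So the embedding extends to $D=E_1\gen\gamma$. By Lemma \ref{l:gap}, $\ell$ is $\prec$ all infinite elements of $D$, and similarly for $\ell^*$. Also $\ell'=\gamma\ell$. Lemma \ref{l:tower} with $\ell_0=\ell$ [and $\ell_{k+1}=\log\ell_k$] yields a larger base which embeds, a contradiction.

\medskip
\noindent\textbf{Fourth step.} \textsl{Every element of $K$ has a best approximation in $E$.} Suppose that $y$ has none. Its nest is transcendental by the first step, and it has a limit in $K^*$ by saturation. So the immediate extension $E\dgen y$ embeds into $K^*$. It is coinitial in $K$, hence $\omega$-free. This contradicts maximality.

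\medskip
By Lemma \ref{l:exp}, any $y\in K\setminus E$ would now have an infinite expansion. Its cut is realised in $K^*$, so Proposition \ref{p:exp} would contradict maximality. Hence $E=K$. This proves Lemma \ref{l:main}, and with it Theorems \ref{th:main} and \ref{th:A}. \qed

\subsection{Non-oscillating trajectories.}
We prove Theorem \ref{th:B}. Take $T=T_{\an}$; the exponential case is $\mathcal R=\R_{\an,\exp}$.

Let $\mathcal H$ be the set of germs at $+\infty$ of the functions $f\circ\xi$, with $f$ definable in $\mathcal R$. Since $\xi$ is non-oscillating, $\mathcal H$ is an elementary extension of $\mathcal R$. By $C^1$ cell decomposition, we may take $f$ to be $C^1$ near a cell which eventually contains $\xi$. Then $(f\circ\xi)'=(\nabla f\cdot X)\circ\xi$. So $\mathcal H$ is a Hardy field, and an [exponential] $H_T$-field with constant field $\R$.

All elements of $\mathcal H$ have finite order over $\R$. This is clear for $\R_{\an}$. For $\R_{\an,\exp}$, write $f(\xi)$ and $X(\xi)$ as compositions of $\cL$-definable functions, $\exp$ and $\log$. The finitely many intermediate values, together with $\xi$, generate a model of $T$ which is stable under $\partial$.

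The case $\mathcal H=\R$ is trivial. Otherwise take $f\in\mathcal H\setminus\R$. By (V2), the value group of $\R\dgen f$ has finite dimension, so this field has a smallest active element $\phi$. If $\phi\succ1$, then $\phi^\dagger$ would be active. But $\phi^\dagger/\phi=-(1/\phi)'\prec1$, as the derivation of a Hardy field is small. Hence $\phi\ple1$, and $1$ is active.

By Proposition \ref{p:ext}, $\mathcal H$ lies in a closed field $K$ with constant field $\R$. An element $x\in K$ with $x'=1$ is infinite. By Lemma \ref{l:tower}, $K$ and $\T$ have a common base whose elements have finite order over $\R$. Take a maximal such common base $E$. The first two steps of the proof of the main lemma use no saturation, and they adjoin only elements of finite order. So $E$ is Liouville closed, and all its nests are transcendental.

Suppose that $y\in\mathcal H\setminus E$. Every element of $K_1=E\dgen y$ has finite order over $E$, hence a best approximation. By Corollary \ref{cor:free}, $E$ is coinitial in $K_1$. Lemma \ref{l:exp} and Proposition \ref{p:exp} then show that $y$ has infinite order, a contradiction.

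So $\mathcal H\subseteq E$, and $\mathcal H$ embeds into $\T_{\an}$ [into $\T_{\an,\exp}$]. The image $\hat\xi$ of $\xi$ has the required properties, by model completeness of $\mathcal R$. \qed

\end{document}
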